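\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathrm G}
\newcommand{\sn}{{\mathbb S}^{n-1}}
\newcommand{\sln}{\operatorname{SL}(n)}
\newcommand{\Rad}{\operatorname{R}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\d}{\,\mathrm{d}}

\title[Affine HLS inequalities on Grassmannians]{Affine Hardy--Littlewood--Sobolev inequalities on Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sharp Hardy--Littlewood--Sobolev inequalities with symmetry group $\sln$ are proved on all real Grassmannians, for every exponent for which the kernel is integrable, and all extremal functions are determined. They extend Lieb's inequality on the line to the kernel $|\det(A-B)|^\lambda$ on square matrices, and the Lutwak--Zhang and Blaschke--Santal\'o inequalities to subspaces of any dimension. The sharp affine $L^p$--$L^q$ inequality for the Radon transform between any two Grassmannians is also obtained, again with all extremal functions.
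\end{abstract}

\maketitle

\section{Introduction}

The best constant in the Hardy--Littlewood--Sobolev inequality (HLS inequality) with equal exponents was found by Lieb \cite{Lieb83}. On the real line, his theorem states that
\begin{equation}\label{eq_Lieb}
\int_\R\int_\R f(x)g(y)\,|x-y|^\lambda\d x\d y\le \pi^{-\lambda-\frac12}\frac{\Gamma(\frac{1+\lambda}2)}{\Gamma(\frac{2+\lambda}2)}\,\|f\|_p\|g\|_p
\end{equation}
for $-1<\lambda<0$ and non-negative $f,g\in L^p(\R)$, where $p=2/(2+\lambda)$. For $\lambda>0$, the reverse inequality holds by results of Dou and Zhu \cite{DouZhu} and Beckner \cite{Beckner}. The symmetry group of \eqref{eq_Lieb} is $\operatorname{SL}(2)$. Lieb's inequality on $\R^n$ and the inequality of Frank and Lieb on the Heisenberg group \cite{FrankLieb} also have symmetry groups of rank one.

In convex geometry, the central role is played by affine inequalities, whose symmetry group $\sln$ has rank $n-1$. Examples are the affine Sobolev inequalities \cite{Zhang99, LYZ} and the inequalities of Milman and Yehudayoff \cite{MY} for affine quermassintegrals. Haddad and Ludwig \cite{HL} obtained affine HLS inequalities on $\R^n$ by replacing the Euclidean norm in the kernel with the gauge that is optimal for the given function (see \cite{LZL} for two functions). Their proof reduces the problem to the Euclidean inequality.

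We are concerned with HLS inequalities in which the kernel itself is covariant under $\sln$, so that this group takes the place of the conformal group. The natural setting is the Grassmannian $\G_k$ of $k$-dimensional subspaces of $\R^n$ with its rotation invariant probability measure. For $E\in\G_k$ and $F\in\G_{n-k}$, let $[E,F]$ be the absolute value of the determinant formed by orthonormal bases of $E$ and $F$. The operators with kernel $[E,F]^\lambda$ are the cosine transforms of integral geometry and valuation theory \cite{AB}. They are Knapp--Stein intertwining operators for $\sln$ \cite{OP}, as the Riesz potentials are for the conformal group. The kernel is integrable precisely for $\lambda>-1$, and our first result covers this whole range.

\begin{theorem}\label{thm_HLS}
Let $1\le k\le n-1$ and $p=n/(n+\lambda)$. For $-1<\lambda<0$ and non-negative $f\in L^p(\G_k)$ and $g\in L^p(\G_{n-k})$,
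\begin{equation}\label{eq_HLS}
\int_{\G_k}\int_{\G_{n-k}} f(E)\,g(F)\,[E,F]^\lambda\d F\d E\le\gamma_{n,k,\lambda}\,\|f\|_p\|g\|_p,
\end{equation}
and for $\lambda>0$ the reverse inequality holds. In both cases, non-zero $f$ and $g$ give equality precisely if $f(E)=a\,|D\cap E|^{n+\lambda}$ and $g(F)=b\,|D\cap F|^{n+\lambda}$ with $a,b>0$ and a centered ellipsoid $D\subset\R^n$.
\end{theorem}

\noindent
Here, $|D\cap E|$ is the volume of $D\cap E$ in $E$, and
\begin{equation}\label{eq_const}
\gamma_{n,k,\lambda}=\int_{\G_k}[E,F]^\lambda\d E=\prod_{i=1}^k\frac{\Gamma(\frac{i+\lambda}2)\,\Gamma(\frac{n-k+i}2)}{\Gamma(\frac i2)\,\Gamma(\frac{n-k+i+\lambda}2)}.
\end{equation}

For $n=2$, inequality \eqref{eq_HLS} is \eqref{eq_Lieb}. For $k=1$ and $\lambda\ge1$, Theorem \ref{thm_HLS} is the inequality of Lutwak and Zhang \cite{LZ} (see also \cite{CG}). Adamczak, Paouris, Pivovarov, and Simanjuntak \cite{APPS} extended that inequality to $0<\lambda<1$ and to those $-1<\lambda<0$ for which $n/\lambda$ is an integer. Our interest is in Grassmannians of higher rank, $2\le k\le n-2$, where to our knowledge the sharp inequality was not known for any $\lambda\ne0$.

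The proof starts, as in Steiner symmetrization on Grassmannians \cite{Christ84, BL, MY}, by singling out a direction. Writing subspaces as graphs, we obtain fibers of dimensions $k$ and $n-k$, and the integral in \eqref{eq_HLS} depends only on the one-dimensional marginals of $f$ and $g$ on these fibers. In higher rank, neither fiber is a line, and Schwarz symmetrization of a fiber may spread out some of its marginals. We therefore rearrange the marginals themselves and use duality to return to a function on the fiber (Proposition \ref{prop_marginals}).

The second basic family of $\sln$ covariant integral operators between Grassmannians (see \cite{GS} for a classification) consists of the Radon transforms. For $j<k$ and $f\in L^1(\G_j)$, let $\Rad f(F)$ be the mean value of $f$ over the $j$-dimensional subspaces of $F\in\G_k$.

\begin{theorem}\label{thm_Radon}
For $1\le j<k\le n-1$ and non-negative $f\in L^{n/k}(\G_j)$,
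\begin{equation}\label{eq_Radon}
\|\Rad f\|_{\frac nj}\le\|f\|_{\frac nk}.
\end{equation}
Equality holds precisely if $f(E)=a\,|D\cap E|^k$ with $a\ge0$ and a centered ellipsoid $D\subset\R^n$.
\end{theorem}

For $j=1$, this is the inequality of Busemann \cite{Busemann}, Busemann and Straus \cite{BS}, and Grinberg \cite{Grinberg} for dual affine quermassintegrals. In a different chart, it is Christ's endpoint estimate for the transform over affine planes \cite{Christ84}, whose extremals were found by Drouot \cite{Drouot} and Flock \cite{Flock}. The case $k=n-1$ is dual to $j=1$. The extension to general $j$ was proposed by Rubin \cite{Rubin}, and Theorem \ref{thm_Radon} settles the remaining cases $2\le j<k\le n-2$. Its proof, given in Section \ref{sec_Radon}, uses no symmetrization. It rests on the observation that $\|\Rad(f\circ\phi^{-1})\|_{n/j}^{n/j}$ is a subharmonic function of $\phi\in\sln$.

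In Section \ref{sec_cor}, we derive sharp HLS inequalities on matrix space, a Blaschke--Santal\'o inequality on Grassmannians, and a sharp inequality on flag manifolds.

\section{Preliminaries}

We recall the one-dimensional rearrangement inequality and record some facts on Grassmannians. All functions are measurable, and functions that agree almost everywhere are identified. The words increasing and decreasing are used in the weak sense.

\subsection{Symmetrization}
The two parts of Theorem \ref{thm_HLS} are proved together. In the \emph{direct case}, we have $-1<\lambda<0$, exponents $q$ satisfy $q>1$, and $\preceq$ stands for $\le$. In the \emph{reverse case}, we have $\lambda>0$ and $q<0$, and $\preceq$ stands for $\ge$. We write $\|f\|_q=(\int f^q)^{1/q}$ and $q'=q/(q-1)$ in both cases. For $f\ge0$ and $g>0$, H\"older's inequality reads
\[
\int fg\preceq\|f\|_{q'}\|g\|_q.
\]
If the norms are positive and finite, equality holds if and only if $f$ is a multiple of $g^{q-1}$.

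Let $\alpha^\star$ denote the symmetric decreasing rearrangement of a non-negative function $\alpha\in L^1(\R)$. For $\delta\ge0$, set $\kappa_\delta(t)=(\delta+|t|)^\lambda$ and
\[
\mathcal E_\delta(\alpha,\beta)=\int_\R\int_\R\alpha(t)\,\kappa_\delta(t-t')\,\beta(t')\d t\d t'.
\]

\begin{lemma}[Riesz, Lieb]\label{lem_Riesz}
For non-negative $\alpha,\beta\in L^1(\R)$, we have $\mathcal E_\delta(\alpha,\beta)\preceq\mathcal E_\delta(\alpha^\star,\beta^\star)$. If $\alpha$ and $\beta$ are non-zero and the two sides are finite and equal, then $\alpha=\alpha^\star(\cdot-c)$ and $\beta=\beta^\star(\cdot-c)$ for some $c\in\R$.
\end{lemma}

\begin{proof}
For strictly symmetric decreasing kernels, and hence in the direct case, this is \cite[Theorems 3.7 and 3.9]{LiebLoss}. In the reverse case, write
\[
\kappa_\delta=\delta^\lambda+\int_0^\infty(1-\ind_{[-r,r]})\,\kappa_\delta'(r)\d r
\]
and apply the Riesz inequality to each kernel $\ind_{[-r,r]}$. Equality forces equality for almost every $r$. It then holds for the kernel $e^{-|t|}$, which is strictly symmetric decreasing.
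\end{proof}

\subsection{Linear maps and Grassmannians}
For a Euclidean space $V$, let $\G_k(V)$ be the Grassmannian of its $k$-dimensional subspaces. If $\phi:V\to V'$ is a linear isomorphism of $m$-dimensional spaces, let $J_\phi(E)$ be the factor by which $\phi$ multiplies volume in $E$. Computing the Jacobian on the tangent space $\operatorname{Hom}(E,V/E)$ gives the well-known formula (see \cite{FT})
\begin{equation}\label{eq_change}
\int_{\G_k(V')}h(E)\d E=|\det\phi|^k\int_{\G_k(V)}h(\phi E)\,J_\phi(E)^{-m}\d E.
\end{equation}
For $\phi\in\sln$, we have $[\phi E,\phi F]\,J_\phi(E)J_\phi(F)=[E,F]$. So both sides of \eqref{eq_HLS} are unchanged by the substitution
\begin{equation}\label{eq_invariance}
(f,g)\mapsto\big(J_\phi^{-n-\lambda}\,f\circ\phi,\ J_\phi^{-n-\lambda}\,g\circ\phi\big).
\end{equation}
If $\phi D$ is the unit ball, then $|D\cap E|$ is a constant multiple of $J_\phi(E)^{-1}$. The product formula in \eqref{eq_const} is obtained by taking for $E$ the span of $k$ independent Gaussian vectors.

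The next lemma is standard (compare \cite{AMR}).

\begin{lemma}\label{lem_proper}
Let $1\le k\le n-1$, and let $\mu$ be an absolutely continuous probability measure on $\G_k$. Then $\Lambda(\phi)=\int\log J_\phi\d\mu$ tends to $\infty$ as $\|\phi\|\to\infty$ with $|\det\phi|=1$.
\end{lemma}

\begin{proof}
Let $s_1\ge\dots\ge s_n$ be the singular values of $\phi$ and $N=s_1\cdots s_k$. Then $N\ge s_1^{1/n}\ge1$ and $J_\phi\ge s_1^{-n}\ge N^{-n^2}$. Moreover, $J_\phi(E)\ge N[E,F]$, where $F$ is spanned by the last $n-k$ singular directions. Choose $0<\varepsilon<1$ such that $\mu\{E:[E,F]<\varepsilon\}\le1/(4n^2)$ for every $F\in\G_{n-k}$. It follows that $\Lambda(\phi)\ge\log\varepsilon+\frac12\log N$.
\end{proof}

A \emph{reflection along} $u\in\sn$ is a linear map that sends $u$ to $-u$ and fixes some hyperplane pointwise.

\begin{lemma}\label{lem_reflections}
Let $\mu$ be as in Lemma \ref{lem_proper}. If for almost every $u\in\sn$ there is a reflection along $u$ that preserves $\mu$, then $\mu$ has density $J_\phi^{-n}$ for some $\phi\in\sln$.
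\end{lemma}

\begin{proof}
The maps $\phi$ with $|\det\phi|=1$ that preserve $\mu$ form a closed group. Since $J_{\phi\psi}(E)=J_\phi(\psi E)J_\psi(E)$, the restriction of $\Lambda$ to this group is a homomorphism into $\R$. It is bounded from below and therefore vanishes. By Lemma \ref{lem_proper}, the group is compact. After replacing $\mu$ by a linear image, we may assume that the group is contained in $\operatorname O(n)$. It then contains almost all, and hence all, orthogonal reflections. So $\mu$ is rotation invariant, and \eqref{eq_change} gives the claim.
\end{proof}

\subsection{Subspaces as graphs}\label{sec_graphs}
Fix $u\in\sn$ and write $\langle a\rangle=(1+|a|^2)^{1/2}$. Every $E\in\G_k$ with $u\notin E$ has a unique representation
\[
E(X,a)=\{x+(a\cdot x)\,u:x\in X\}
\]
with $X\in\G_k(u^\perp)$ and $a\in X$, and $\operatorname{dist}(u,E)=\langle a\rangle^{-1}$. For a random $E$, the square of this distance has a beta distribution with parameters $(n-k)/2$ and $k/2$. Combined with invariance under $\operatorname O(u^\perp)$, this gives
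\begin{equation}\label{eq_chart}
\d E=\langle a\rangle^{-n}\d a\d X,
\end{equation}
where $\d X$ is a suitable multiple of the invariant probability measure.

For almost all $X\in\G_k(u^\perp)$ and $Y\in\G_{n-k}(u^\perp)$, the intersection $X\cap Y$ is a line. Choose orthonormal bases of $X$ and $Y$ that share a vector on this line, and lift them to $E(X,a)$ and $E(Y,b)$. Subtracting one lift of the common vector from the other in the determinant, we obtain
\begin{equation}\label{eq_det}
\langle a\rangle\langle b\rangle\,[E(X,a),E(Y,b)]=|a\cdot v-b\cdot v|,
\end{equation}
where $v=v(X,Y)$ is a non-zero vector in $X\cap Y$ that does not depend on $a$ and $b$. We choose its sign measurably.

\section{Rearrangement of Marginals}

For non-negative $h\in L^1(\R^d)$ and $v\in\R^d\setminus\{0\}$, the \emph{marginal} $\M_vh$ is the density of the image of $h(a)\d a$ under $a\mapsto a\cdot v$. We have
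\begin{equation}\label{eq_Q}
\int_{-r}^r(\M_vh)^\star=Q_h(v/r),\qquad\text{where}\quad Q_h(v)=\max_{|A|=2}\int_{\R^d}h(a)\,\ind_A(a\cdot v)\d a.
\end{equation}
The maximum over $A\subset\R$ equals the supremum over a fixed countable family of sets, so the rearranged marginals depend measurably on parameters.

We start with an identity. It is in the spirit of Csik\'os's formula for unions of balls \cite{Csikos} and of the use of two extra dimensions by Bezdek and Connelly \cite{BC}. A related passage from Gaussians to non-integer powers occurs in \cite{BCT}.

\begin{lemma}\label{lem_identity}
Let $v_1,\dots,v_N$ span $\R^m=\R^{m-1}\oplus\R e_m$. For $a,b,b'\in\R^{m-1}$ and $t\in\R$, let $z_t(a,b,b')\in\R^N$ have the coordinates
\[
((a+te_m)\cdot v_i)^2+(b\cdot v_i)^2+(b'\cdot v_i)^2.
\]
If $\psi\in C_c^\infty(\R^N)$, then
\begin{multline}\label{eq_identity}
\frac{\d}{\d t}\int\psi(z_t(a,0,0))\d a\\
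=-\frac{2t}{\pi^{m-1}}\sum_{|I|=m}\det(v_i:i\in I)^2\iiint(-1)^m(\partial_I\psi)(z_t(a,b,b'))\d a\d b\d b',
\end{multline}
where $I$ runs over subsets of $\{1,\dots,N\}$ and $\partial_I=\prod_{i\in I}\partial_i$.
\end{lemma}

\begin{proof}
First, consider $\psi(z)=e^{-\zeta\cdot z}$ with $\zeta_1,\dots,\zeta_N>0$. Let $T=\sum_i\zeta_i\,v_i\otimes v_i$, and let $T_0$ be its upper left $(m-1)\times(m-1)$ block. The integral on the left side is
\[
W(t)=\pi^{\frac{m-1}2}(\det T_0)^{-\frac12}\exp\Big(-t^2\,\frac{\det T}{\det T_0}\Big).
\]
On the right side, the integration over $b$ and $b'$ contributes $\pi^{m-1}/\det T_0$, and
\[
\sum_{|I|=m}\det(v_i:i\in I)^2\prod_{i\in I}\zeta_i=\det T
\]
by the Cauchy--Binet formula. So the right side equals $-2t\,W(t)\det T/\det T_0=W'(t)$.

Both sides are holomorphic in $\zeta$ for $\operatorname{Re}\zeta_i>0$, so \eqref{eq_identity} holds for all such $\zeta$. By Fourier inversion applied to $e^{z_1+\dots+z_N}\psi(z)$, every $\psi\in C_c^\infty(\R^N)$ is an integral of the functions $e^{-\zeta\cdot z}$ with $\operatorname{Re}\zeta_i=1$ against a Schwartz function of $\operatorname{Im}\zeta$. Fubini's theorem completes the proof.
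\end{proof}

We call $\Phi\in C^\infty([0,\infty))$ \emph{$m$-increasing} if $\Phi,\Phi',\dots,\Phi^{(m)}\ge0$. For a finite measure $\tau$ on $\R^m\setminus\{0\}$, set
\[
S_\tau(x)=\int\ind_{[-1,1]}(x\cdot v)\d\tau(v).
\]

\begin{lemma}\label{lem_sections}
Let $L\subset\R^m$ be an origin-symmetric convex body, $\tau$ finitely supported, and $\Phi$ an $m$-increasing function. Then all marginals of $\,\ind_L\,\Phi(S_\tau)$ are symmetric decreasing.
\end{lemma}

\begin{proof}
It suffices to consider the direction $e_m$. Let $\tau$ have masses $\tau_i$ at $v_i$ for $i\le N_0$. The assertion is stable under limits in $L^1$. So we may assume that $L$ is given by finitely many inequalities $|x\cdot v_i|\le1$ with $N_0<i\le N$. We may also replace $\ind_{[-1,1]}(t)$ throughout by $\eta(t^2)$, where $\eta\in C_c^\infty(\R)$ takes values in $[0,1]$ and is decreasing on $[0,\infty)$. The marginal is then the even function $t\mapsto\int\psi(z_t(a,0,0))\d a$ with
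\[
\psi(z)=\Phi\Big(\sum_{i\le N_0}\tau_i\,\eta(z_i)\Big)\prod_{i>N_0}\eta(z_i).
\]
Since the $v_i$ with $i>N_0$ span $\R^m$, the points $z_t(a,b,b')$ in the support of $\psi$ form a bounded set. Multiplying $\psi$ by a cutoff function that is $1$ on a large ball therefore changes neither side of \eqref{eq_identity}, and this identity holds for $\psi$.

In $\partial_I\psi$, no variable is differentiated twice. So $\partial_I\psi$ is the product of a derivative of $\Phi$ of order at most $m$, of $m$ factors $\eta'(z_i)$, and of non-negative factors. Hence $(-1)^m\partial_I\psi\ge0$ on $[0,\infty)^N$, and the marginal is decreasing for $t\ge0$.
\end{proof}

\begin{lemma}\label{lem_sliding}
Let $L\subset\R^d$ be an origin-symmetric convex body, and let $\tau$ have masses $\tau_1,\dots,\tau_N$ at $v_1,\dots,v_N\ne0$. If $\Phi$ is $(d+1)$-increasing and $A_1,\dots,A_N\subset\R$ have measure $2$, then
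\[
\int_L\Phi\Big(\sum_{i=1}^N\tau_i\,\ind_{A_i}(a\cdot v_i)\Big)\d a\le\int_L\Phi(S_\tau(a))\d a.
\]
\end{lemma}

\begin{proof}
We slide intervals as in \cite{BLL}. By approximation, let each $A_i$ be a finite union of disjoint, non-degenerate compact intervals. Replace every such interval $[c-r,c+r]$ by $[tc-r,tc+r]$. The condition $|a\cdot v_i-tc|\le r$ describes an origin-symmetric slab of points $(a,t)\in\R^{d+1}$. The resulting integral over $L$ is continuous in $t$. By Lemma \ref{lem_sections}, applied to $L\times[-2,2]$, it is decreasing on $[0,1]$.

Now lower $t$ from $1$ until two intervals of the same set touch, merge them, and start again with the new sets. After finitely many steps, every set is an interval of length $2$, and we can lower $t$ to $0$.
\end{proof}

A \emph{profile} is a continuous, even function $\chi:\R\to[0,\infty)$ that is decreasing on $[0,\infty)$ in the direct case and increasing on $[0,\infty)$ in the reverse case. The following result says that H\"older's inequality survives when all marginals are rearranged at the same time.

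\begin{proposition}\label{prop_marginals}
Let $q>d$ or $q<0$, and let $L\subset\R^d$ be an origin-symmetric convex body. Let profiles $\chi_y$ and vectors $v_y\in\R^d\setminus\{0\}$ depend measurably on a point $y$ of a finite measure space. Set $r_y=\max_{a\in L}a\cdot v_y$, assume that $\int\chi_y(0)\d y$ and $\int\chi_y(r_y)\d y$ are positive and finite, and define
\[
S(a)=\int\chi_y(a\cdot v_y)\d y
\]
for $a\in L$. Then all marginals of $\,\ind_L\,S^{q-1}$ are symmetric decreasing, and
\begin{equation}\label{eq_marginals}
\int\int_\R\chi_y(t)\,(\M_{v_y}h)^\star(t)\d t\d y\preceq\|h\|_{q'}\,\|S\|_{L^q(L)}
\end{equation}
for every bounded $h\ge0$ that vanishes outside $L$.
\end{proposition}

\begin{proof}
Upper signs refer to the direct case and lower signs to the reverse case. For $|t|\le r_y$,
\[
\chi_y(t)=\chi_y(r_y)\pm\int_{(0,r_y]}\ind_{[-r,r]}(t)\,|\mathrm d\chi_y|(r).
\]
Let $c=\int\chi_y(r_y)\d y$, and let $\tau$ be the image of $|\mathrm d\chi_y|(r)\d y$ under $(y,r)\mapsto v_y/r$. The total mass $|\tau|$ is finite, and $|\tau|<c$ in the reverse case. We have $S=c\pm S_\tau$ on $L$. Since $(\M_{v_y}h)^\star$ vanishes outside $[-r_y,r_y]$, it follows from \eqref{eq_Q} that the left side of \eqref{eq_marginals} is
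\[
c\,\|h\|_1\pm\int Q_h\d\tau.
\]

Thus both assertions depend only on $c$ and $\tau$. By the strong law of large numbers and Fubini's theorem, there are finitely supported measures $\tau^{(N)}$ of mass $|\tau|$ such that $\int Q_h\d\tau^{(N)}\to\int Q_h\d\tau$ and $S_{\tau^{(N)}}\to S_\tau$ almost everywhere. The functions $c\pm S_{\tau^{(N)}}$ lie between fixed positive constants. So we may assume that $\tau$ has masses $\tau_i$ at finitely many points $v_i$.

On $[0,|\tau|]$, the function $t\mapsto(c\pm t)^{q-1}$ agrees with a $d$-increasing function, and $t\mapsto(c\pm t)^q$ agrees with a $(d+1)$-increasing function. In the direct case, this holds because $q>d$. In the reverse case, all derivatives are positive on $[0,c)$, and we cut off the highest relevant derivative between $|\tau|$ and $c$. The first assertion now follows from Lemma \ref{lem_sections}. For the second, let $A_i$ attain the maximum in $Q_h(v_i)$. H\"older's inequality and Lemma \ref{lem_sliding} give
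\begin{align*}
c\,\|h\|_1\pm\int Q_h\d\tau&=\int_Lh(a)\Big(c\pm\sum_i\tau_i\,\ind_{A_i}(a\cdot v_i)\Big)\d a\\
&\preceq\|h\|_{q'}\Big(\int_L\Big(c\pm\sum_i\tau_i\,\ind_{A_i}(a\cdot v_i)\Big)^q\d a\Big)^{\frac1q}\\
&\preceq\|h\|_{q'}\,\|c\pm S_\tau\|_{L^q(L)}.\qedhere
\end{align*}
\end{proof}

\section{Affine HLS Inequalities on Grassmannians}

We first solve a compact problem with a subcritical exponent. Let
\[
n-1<q<-n/\lambda\quad\text{in the direct case},\qquad-n/\lambda<q<0\quad\text{in the reverse case},
\]
so that $\theta=n+\lambda q>0$. Equip $C_k=\G_k\times[0,1]$ with the measure $r^{n-1}\d r\d E$. One may think of $C_k$ as the set of simple $k$-vectors of norm at most $1$. For $\delta>0$ and bounded, non-negative functions $f$ on $C_k$ and $g$ on $C_{n-k}$, let
\[
I_\delta(f,g)=\int_{C_k}\int_{C_{n-k}}f(E,r)\,g(F,r')\,\kappa_\delta(rr'[E,F]).
\]

Fix $u\in\sn$. For $x=(X,s)\in\G_k(u^\perp)\times(0,1)$, set $\d x=s^{n-1}\d s\d X$, and let $L_x$ be the ball $\{a\in X:s\langle a\rangle\le1\}$. By \eqref{eq_chart}, the map
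\[
(x,a)\mapsto(E(X,a),s\langle a\rangle),\qquad a\in L_x,
\]
identifies $\d a\d x$ with the measure on $C_k$. Let $f_x$ be the function on $X$ that corresponds to $f$ on $L_x$ and vanishes elsewhere. We use the same notation with $y=(Y,s')$ and $b\in L_y$ on $C_{n-k}$. By \eqref{eq_det},
\begin{equation}\label{eq_det_cone}
|a\cdot v-b\cdot v|=rr'[E,F]\le1,\qquad\text{where }v=ss'\,v(X,Y).
\end{equation}
Hence Lemma \ref{lem_Riesz} gives
\begin{equation}\label{eq_star}
\begin{split}
I_\delta(f,g)&=\iint\mathcal E_\delta(\M_vf_x,\M_vg_y)\d x\d y\\
&\preceq\iint\mathcal E_\delta\big((\M_vf_x)^\star,(\M_vg_y)^\star\big)\d x\d y.
\end{split}
\end{equation}
We denote the last integral by $I_\delta^\star(f,g)$.

\begin{lemma}\label{lem_cone}
For $u\in\sn$ and bounded, non-negative $f$ on $C_k$ and $g$ on $C_{n-k}$,
\[
I_\delta^\star(f,g)\preceq\gamma_{n,k,\lambda}\,\theta^{-\frac2q}\,\|f\|_{q'}\|g\|_{q'}.
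\]
\end{lemma}

\begin{proof}
Let $K$ be the best constant in $I_\delta(f,g)\preceq K\|f\|_{q'}\|g\|_{q'}$.

First, we show that
\begin{equation}\label{eq_same_constant}
I_\delta^\star(f,g)\preceq K\,\|f\|_{q'}\|g\|_{q'}.
\end{equation}
Let $f$ and $g$ be non-zero. The functions $\chi_{x,y}=\kappa_\delta*(\M_vg_y)^\star$ are profiles. By \eqref{eq_det_cone}, the values $\chi_{x,y}(a\cdot v)$ for $a\in L_x$ lie between $\kappa_\delta(0)\|g_y\|_1$ and $\kappa_\delta(1)\|g_y\|_1$. So
\[
S_x(a)=\int\chi_{x,y}(a\cdot v)\d y,\qquad a\in L_x,
\]
defines a function $S$ on $C_k$ that lies between positive constants, and Proposition \ref{prop_marginals} applies on $L_x$. Let $\tilde f$ be the positive multiple of $S^{q-1}$ with $\|\tilde f\|_{q'}=\|f\|_{q'}$. By the proposition, the marginals of $\tilde f_x$ are symmetric decreasing, and
\[
I_\delta^\star(f,g)\preceq\int\|f_x\|_{q'}\|S_x\|_{L^q(L_x)}\d x\preceq\|f\|_{q'}\|S\|_q=\int_{C_k}\tilde f\,S=I_\delta^\star(\tilde f,g).
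\]
Keeping $\tilde f$ fixed and exchanging the roles of the variables, we obtain $\tilde g$ with $\|\tilde g\|_{q'}=\|g\|_{q'}$, with symmetric decreasing marginals, and with $I_\delta^\star(\tilde f,g)\preceq I_\delta^\star(\tilde f,\tilde g)$. Since $I_\delta^\star(\tilde f,\tilde g)=I_\delta(\tilde f,\tilde g)$, this proves \eqref{eq_same_constant}.

Second, we show that $K$ is attained. The kernel of $I_\delta$ is positive and continuous on a compact space. Let $T$ be the corresponding integral operator. For given $g$ with $\|g\|_1=1$, an optimal choice of $f$ is $(Tg)^{q-1}$. These functions are equicontinuous and lie between fixed positive constants. The same holds for the optimal $g$ given $f$. Improving an extremizing sequence in each variable in turn and using the Arzel\`a--Ascoli theorem, we obtain an extremal pair $(f,g)$ of positive continuous functions.

Third, we estimate $K$. By \eqref{eq_same_constant}, this pair gives equality in \eqref{eq_star} for every $u$. By Lemma \ref{lem_Riesz}, the marginal $\M_vf_x$ is symmetric about some point for almost all $(x,y)$. Its support is a bounded interval centered at the origin, so it is even. For fixed $X$ and random $Y$, the line $X\cap Y$ is uniformly distributed in $X$. Hence, for almost every $x$, the Fourier transform of $f_x$ is real and $f_x$ is even. This means that $f$ is invariant under the orthogonal reflection in $u^\perp$. Since $u$ is arbitrary, $f$ depends only on $r$, and so does $g$. Using $\kappa_\delta(t)\preceq|t|^\lambda$ and H\"older's inequality, we conclude that
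\[
I_\delta(f,g)\preceq\gamma_{n,k,\lambda}\int_0^1f(r)\,r^{\lambda+n-1}\d r\int_0^1g(r)\,r^{\lambda+n-1}\d r\preceq\gamma_{n,k,\lambda}\,\theta^{-\frac2q}\,\|f\|_{q'}\|g\|_{q'}.
\]
Thus $K\preceq\gamma_{n,k,\lambda}\,\theta^{-2/q}$.
\end{proof}

We return to non-negative functions $f$ on $\G_k$ and $g$ on $\G_{n-k}$, and to $p=n/(n+\lambda)$. For fixed $u\in\sn$, set
\[
f_X(a)=\langle a\rangle^{-n-\lambda}f(E(X,a)),\qquad g_Y(b)=\langle b\rangle^{-n-\lambda}g(E(Y,b)).
\]
Let $B(f,g)$ be the left side of \eqref{eq_HLS}. By \eqref{eq_chart} and \eqref{eq_det}, with $v=v(X,Y)$,
\begin{equation}\label{eq_B}
f(E)^p\d E=f_X(a)^p\d a\d X,\qquad B(f,g)=\iint\mathcal E_0(\M_vf_X,\M_vg_Y)\d X\d Y.
\end{equation}

\begin{lemma}\label{lem_critical}
If $f_X$ and $g_Y$ are integrable for almost all $X$ and $Y$, then
\[
B(f,g)\preceq\iint\mathcal E_0\big((\M_vf_X)^\star,(\M_vg_Y)^\star\big)\d X\d Y\preceq\gamma_{n,k,\lambda}\,\|f\|_p\|g\|_p.
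\]
\end{lemma}

\begin{proof}
The first inequality is Lemma \ref{lem_Riesz}. Denote the middle term by $B^\star$. By monotone convergence, we may assume that $f$ and $g$ are bounded and that $f_X(a)$ and $g_Y(b)$ vanish for $\langle a\rangle,\langle b\rangle>1/\rho$, where $0<\rho<1$. For $0<\varepsilon<\rho$, define a bounded function $\bar f$ on $C_k$ by
\[
\bar f_{(X,s)}=s^{\lambda(q-1)}\,\ind_{(\varepsilon,\rho)}(s)\,f_X,
\]
and define $\bar g$ in the same way. Let $\sigma=\int_\varepsilon^\rho s^{\theta-1}\d s$. Since $\kappa_0$ is homogeneous of degree $\lambda$,
\[
\lim_{\delta\to0}I_\delta^\star(\bar f,\bar g)=\sigma^2B^\star,\qquad\text{while}\qquad\|\bar f\|_{q'}^{q'}=\sigma\iint f_X^{q'}\d a\d X.
\]
Lemma \ref{lem_cone} therefore implies that
\[
B^\star\preceq\gamma_{n,k,\lambda}\,(\theta\sigma)^{-\frac2q}\Big(\iint f_X^{q'}\d a\d X\Big)^{\frac1{q'}}\Big(\iint g_Y^{q'}\d b\d Y\Big)^{\frac1{q'}}.
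\]
As $\varepsilon\to0$, we have $\theta\sigma\to\rho^\theta$. Now let $q\to-n/\lambda$, so that $\theta\to0$ and $q'\to p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_HLS}}
The inequalities follow from Lemma \ref{lem_critical} by truncation and monotone convergence. Constant functions give equality. By \eqref{eq_invariance}, so do all pairs listed in the theorem.

Conversely, let $(f,g)$ be a non-zero extremal pair, and set $Tg(E)=\int g(F)[E,F]^\lambda\d F$. This function is lower semicontinuous and positive, and hence bounded away from zero. Since $B(f,g)<\infty$, it follows that $f\in L^1(\G_k)$. Similarly, $g\in L^1(\G_{n-k})$. By the equality case of H\"older's inequality, $f$ is a multiple of $(Tg)^{q-1}$ with $q=-n/\lambda$, and $g$ is determined by $f$ in the same way. Since $\|g\|_1\preceq Tg$, the function $f$ is bounded away from zero, and so is $g$.

It suffices to show that $f$ is a multiple of $J_\phi^{-n-\lambda}$ for some $\phi\in\sln$. Indeed, by \eqref{eq_invariance} we may then assume that $f$ is constant, in which case $g$ is constant as well. By symmetry, we may assume that $k\le n-k$.

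For $i\in\{0,1\}$, it follows from \eqref{eq_chart} that
\[
\iint\langle a\rangle^if_X(a)\d a\d X=\int_{\G_k}f(E)\operatorname{dist}(u,E)^{\lambda-i}\d E.
\]
The right side is integrable over $u\in\sn$ if $i-\lambda<n-k$. The same holds for $g$ if $i-\lambda<k$. So, for almost every $u$, almost all $f_X$ and $g_Y$ are integrable, and they have finite first moments if $k\ge2$. Fix such a $u$. There is equality throughout in Lemma \ref{lem_critical}. By Lemma \ref{lem_Riesz}, for almost all $(X,Y)$,
\begin{equation}\label{eq_centers}
\M_vf_X\text{ and }\M_vg_Y\text{ are symmetric about the same point.}
\end{equation}

First, let $k\ge2$, and let $a_X\in X$ and $b_Y\in Y$ be the centroids of $f_X$ and $g_Y$. Taking Fourier transforms, we see from \eqref{eq_centers} that $f_X$ is symmetric about $a_X$ for almost every $X$. Moreover,
\[
a_X\cdot w=b_Y\cdot w
\]
for almost all triples $(w,X,Y)$ with $0\ne w\in X\cap Y$, since $(w,X,Y)\mapsto(X,Y)$ is a submersion almost everywhere on the manifold of these triples. For fixed $w$, the subspaces $X$ and $Y$ vary independently. So, for almost every $w\in u^\perp$, the number $a_X\cdot w$ has the same value $c(w)$ for almost every $X\ni w$, and $c(tw)=t\,c(w)$ for $t\ne0$.

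Since $k\ge2$, we may choose a generic $X$ through two generic vectors, and we obtain $c(w+w')=c(w)+c(w')$ for almost all $(w,w')$. By Fubini's theorem, there is a basis $w_1,\dots,w_{n-1}$ of $u^\perp$ such that $c(\sum t_iw_i)=\sum t_i\,c(w_i)$ for almost all $t\in\R^{n-1}$. Hence there is $z\in u^\perp$ such that $a_X$ is the orthogonal projection of $z$ to $X$ for almost every $X$. The map
\[
x+tu\mapsto x+(2\,z\cdot x-t)\,u,\qquad x\in u^\perp,
\]
is a reflection along $u$ that sends $E(X,a)$ to $E(X,2a_X-a)$. By \eqref{eq_B}, it preserves $f^p\d E$. Lemma \ref{lem_reflections} completes the proof in this case.

Second, let $k=1$, and consider the locally bounded function
\[
H(x)=|x|^2f(\R x)^{-\frac2{n+\lambda}}
\]
on $\R^n$. For almost every $V\in\G_2$, the measure $f^{2/(n+\lambda)}\d E$ on $\G_1(V)$ is finite. If $V=X+\R u$, it corresponds to a multiple of $f_X^{2/(n+\lambda)}\d a$. By \eqref{eq_centers}, it is preserved by a reflection of $V$ along $u$. By Fubini's theorem and Lemma \ref{lem_reflections} in dimension two, the restriction of $H$ to almost every $V\in\G_2$ is a quadratic form. Thus
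\[
H(x+y)+H(x-y)=2H(x)+2H(y)
\]
for almost all $(x,y)$. Applying $\partial_{x_i}\partial_{y_j}$ in the sense of distributions shows that the second derivatives of $H$ are constant. So $H$ is a quadratic form. It is positive definite, because $H^{-n/2}=f^p$ is integrable on $\sn$. Hence $f$ is a multiple of $J_\phi^{-n-\lambda}$ for some $\phi\in\sln$.\qed

\section{The Radon Transform between Grassmannians}\label{sec_Radon}

Throughout this section, $1\le j<k\le n-1$ and $q=n/j$. We sum second variations along the symmetry group, an idea used by Lawson and Simons \cite{LS} and by Frank and Lieb \cite{FrankLieb}. As in Hang and Wang \cite{HW}, we work with subcritical exponents. Since we do not know in advance that $\Rad$ is bounded in the subcritical range, the exponent is lowered in small steps.

Applying \eqref{eq_change} to $\phi:F\to\phi F$, where $\phi\in\sln$, we obtain
\begin{equation}\label{eq_covariance}
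\Rad f(\phi F)=J_\phi(F)^j\,\Rad\big(J_\phi^{-k}\,f\circ\phi\big)(F).
\end{equation}
Define $\phi\cdot f$ by $(\phi\cdot f)(\phi E)=J_\phi(E)^kf(E)$. Then \eqref{eq_change} and \eqref{eq_covariance} give
\begin{equation}\label{eq_action}
\|\Rad(\phi\cdot f)\|_q=\|\Rad f\|_q,\qquad\|\phi\cdot f\|_r^r=\int_{\G_j}f^rJ_\phi^{kr-n}\d E
\end{equation}
for $f\ge0$ and $r\ge1$. Since $f\circ\phi^{-1}=\phi\cdot(fJ_\phi^{-k})$, we also have
\begin{equation}\label{eq_composition}
\|\Rad(f\circ\phi^{-1})\|_q=\|\Rad(fJ_\phi^{-k})\|_q,\qquad\|f\circ\phi^{-1}\|_r^r=\int_{\G_j}f^rJ_\phi^{-n}\d E.
\end{equation}

\subsection{Auxiliary results}
Let $P_E$ be the orthogonal projection to $E$, and let $P$ be the matrix-valued function $E\mapsto P_E$ on $\G_j$. For matrices, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ denote the Hilbert--Schmidt inner product and norm. The next lemma concerns functions with isotropic sections (for $j=1$, compare \cite{MRS}).

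\begin{lemma}\label{lem_isotropic}
If $f\in L^1(\G_j)$ satisfies
\begin{equation}\label{eq_isotropic}
\Rad(fP)(F)=\frac jk\,\Rad f(F)\,P_F
\end{equation}
for almost every $F\in\G_k$, then $\Rad f$ is constant.
\end{lemma}

\begin{proof}
The solutions of \eqref{eq_isotropic} form a closed, rotation invariant subspace of $L^1(\G_j)$. After convolution on $\operatorname{SO}(n)$, we may assume that $f$ is smooth. For a matrix $Z$, let $D_Zf(E)$ be the derivative of $f(e^{tZ}E)$ at $t=0$. Let $(\Omega_i)$ be an orthonormal basis of the skew-symmetric matrices. Each $D_{\Omega_i}$ commutes with $\Rad$, and $D_{\Omega_i}f$ also satisfies \eqref{eq_isotropic}.

Let $Z$ be symmetric and traceless. The matrix $ZP_E-P_EZ$ is skew-symmetric and differs from $Z$ by a matrix that maps $E$ into itself. Hence
\[
D_Zf(E)=\sum_i\langle ZP_E-P_EZ,\Omega_i\rangle\,D_{\Omega_i}f(E),
\]
and the same formula holds on $\G_k$. Applying \eqref{eq_isotropic} to each $D_{\Omega_i}f$, we get
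\[
\Rad D_Zf=\frac jk\,D_Z\Rad f.
\]
On the other hand, differentiating \eqref{eq_covariance} along $\phi=e^{tZ}$ and using \eqref{eq_isotropic} gives
\[
D_Z\Rad f=\Rad D_Zf+j\tr(ZP_F)\Rad f-k\Rad(f\tr(ZP))=\Rad D_Zf.
\]
Since $j<k$, it follows that $D_Z\Rad f=0$. The vector fields $D_Z$ span all tangent spaces of $\G_k$, so $\Rad f$ is constant.
\end{proof}

For a smooth function $h$ on $\sln$, let $\nabla h$ and $\Delta h$ be the gradient and the Laplacian at $Z=0$ of the function $Z\mapsto h(e^Z)$ on the Euclidean space of symmetric, traceless matrices. For $E\in\G_j$, expanding the Gram determinant gives
\[
\log J_{e^Z}(E)=\tr(ZP_E)+|(I-P_E)ZP_E|^2+O(|Z|^3).
\]
So $\nabla\log J_\phi(E)=P_E-\frac jnI$, which has squared norm $j(n-j)/n$, and $\Delta\log J_\phi(E)=j(n-j)$. Consequently,
\begin{equation}\label{eq_Laplace}
\nabla J_\phi(E)^{-m}=-m\Big(P_E-\frac jnI\Big),\qquad\Delta J_\phi(E)^{-m}=-\frac{m(n-m)\,j(n-j)}n
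\end{equation}
for $m\in\R$. For $m=n$, this is the harmonicity of Furstenberg's Poisson kernel \cite{Furstenberg}.

\begin{lemma}\label{lem_subharmonic}
Let $r>1$, and let $f\in L^r(\G_j)$ be non-negative and non-zero with $\Rad f\in L^q(\G_k)$. The functions $N_r(\phi)=\|f\circ\phi^{-1}\|_r$ and $W(\phi)=\|\Rad(f\circ\phi^{-1})\|_q$ are smooth, and at the identity
\begin{gather}
\Delta N_r=-(r-1)\frac{|\nabla N_r|^2}{N_r},\qquad\nabla\|\phi\cdot f\|_r=-\frac{kr-n}n\,\nabla N_r,\label{eq_N}\\
\Delta W\ge-(q-1)\frac{|\nabla W|^2}W.\label{eq_W}
\end{gather}
If equality holds in \eqref{eq_W}, then $\Rad f$ is constant.
\end{lemma}

\begin{proof}
In \eqref{eq_action} and \eqref{eq_composition}, the right sides depend on $\phi$ only through the smooth, positive function $J_\phi$. So we may differentiate under the integral signs. By \eqref{eq_Laplace}, we have $\Delta N_r^r=0$, and both formulas in \eqref{eq_N} follow.

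Where $\Rad f(F)>0$, set $M_F=\Rad(fP)(F)/\Rad f(F)$. By \eqref{eq_composition} and \eqref{eq_Laplace},
\[
\Delta W^q=q\int_{\G_k}(\Rad f)^q\Big((q-1)k^2\Big|M_F-\frac jnI\Big|^2-\frac{k(n-k)\,j(n-j)}n\Big)\d F.
\]
Since $M_F=P_FM_FP_F$ and $\tr M_F=j$, we have
\[
\Big|M_F-\frac jnI\Big|^2=\Big|M_F-\frac jkP_F\Big|^2+\frac{j^2(n-k)}{kn}.
\]
As $q-1=(n-j)/j$, the constant terms cancel, and
\[
\Delta W^q=q(q-1)k^2\int_{\G_k}(\Rad f)^q\,\Big|M_F-\frac jkP_F\Big|^2\d F\ge0.
\]
This is \eqref{eq_W}. Equality implies \eqref{eq_isotropic}, and Lemma \ref{lem_isotropic} applies.
\end{proof}

\begin{lemma}\label{lem_compact}
If $\,\Rad:L^{p_0}(\G_j)\to L^q(\G_k)$ is bounded and $1\le p_0<s<\infty$, then $\Rad:L^s(\G_j)\to L^q(\G_k)$ is compact.
\end{lemma}

\begin{proof}
We first show that $\Rad$ is compact on $L^2$. Let $E_0=\R^j$, and consider the subgroups $K_i=\operatorname{SO}(i)\times\operatorname{SO}(n-i)$. For $\vartheta\in\operatorname{SO}(n)$,
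\[
(\Rad^*\Rad)^jf(\vartheta E_0)=\int_{\G_j}f(\vartheta E)\d\nu(E),
\]
where $\nu$ is the image of the Haar measure on $(K_j\times K_k)^j$ under
\[
(\vartheta_1,\vartheta_1',\dots,\vartheta_j,\vartheta_j')\mapsto\vartheta_1\vartheta_1'\cdots\vartheta_j\vartheta_j'E_0.
\]
This map is onto, since any subspace is reached from $E_0$ by $j$ exchanges of a single basis vector, each of which takes place in a $k$-dimensional subspace. The map is real analytic on a connected manifold. So it has full rank at some point by Sard's theorem, and therefore almost everywhere. Hence $\nu$ is absolutely continuous, and $(\Rad^*\Rad)^j$ is a convolution with an integrable function on a compact group. It is thus compact. By the spectral theorem, so are $\Rad^*\Rad$ and $\Rad$.

Now split the functions in the unit ball of $L^s$ as $f\ind_{\{|f|\le t\}}+f\ind_{\{|f|>t\}}$. The images of the first parts are uniformly bounded and precompact in $L^2$, hence precompact in $L^q$. The second parts have $L^{p_0}$ norm at most $t^{1-s/p_0}$, which tends to $0$ as $t\to\infty$.
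\end{proof}

\subsection{Proof of Theorem \ref{thm_Radon}}
Call $r\ge n/k$ \emph{good} if $\|\Rad f\|_q\le\|f\|_r$ for all $f\in L^r(\G_j)$. By Jensen's inequality, $q$ is good. Since it suffices to test bounded functions, the infimum $p_0$ of the good exponents is good. Suppose that $p_0>n/k$. Choose $r$ and $s$ with $n/k<r<p_0<s$ so close to $p_0$ that
\begin{equation}\label{eq_close}
(q-1)\,\beta^2\le s-1,\qquad\text{where }\beta=\frac{k(s-r)}{kr-n}.
\end{equation}
For $\varepsilon>0$, let $K$ be the best constant in
\begin{equation}\label{eq_penalized}
\|\Rad h\|_q\le K\big(\|h\|_r+\varepsilon\|h\|_s\big),\qquad h\in L^s(\G_j).
\end{equation}
By Lemma \ref{lem_compact} and weak lower semicontinuity of the norms, there is $f\ge0$ with $\|f\|_r+\varepsilon\|f\|_s=1$ and $\|\Rad f\|_q=K$. In the notation of Lemma \ref{lem_subharmonic}, set $A=\nabla N_r$ and $B=\varepsilon\nabla N_s$.

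By \eqref{eq_action} and \eqref{eq_penalized}, the function $\|\phi\cdot f\|_r+\varepsilon\|\phi\cdot f\|_s$ has a minimum at the identity. So \eqref{eq_N} gives $(kr-n)A+(ks-n)B=0$, that is,
\[
A+B=-\beta B.
\]
The function $W-K(N_r+\varepsilon N_s)$ has a maximum at the identity. Hence $\nabla W=-K\beta B$. Using \eqref{eq_W}, \eqref{eq_N}, and $\varepsilon\|f\|_s\le1$, we obtain
\[
-(q-1)\,\beta^2K|B|^2\le\Delta W\le K(\Delta N_r+\varepsilon\Delta N_s)\le-(s-1)\,K|B|^2.
\]
By \eqref{eq_close}, equality holds throughout. So $\Rad f$ is constant by Lemma \ref{lem_subharmonic}, and
\[
K=\|\Rad f\|_1=\|f\|_1\le\|f\|_r\le1.
\]
Letting $\varepsilon\to0$ in \eqref{eq_penalized} shows that $r$ is good, a contradiction. Thus $p_0=n/k$, which proves \eqref{eq_Radon}.

For the equality case, let $p=n/k$. By \eqref{eq_action}, both sides of \eqref{eq_Radon} are invariant under $f\mapsto\phi\cdot f$. The functions listed in the theorem are the images of the constants, so they give equality. Conversely, let $f\ge0$ give equality, with $\|f\|_p=1$. The measure $(\phi\cdot f)^p\d E$ is the image of $f^p\d E$ under $\phi$. By Lemma \ref{lem_proper}, we may therefore assume that $\int f^p\log J_\phi\d E$ is minimal at the identity. Then
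\[
\int_{\G_j}f(E)^p\Big(P_E-\frac jnI\Big)\d E=0.
\]
So $\nabla N_p=0$ and, by \eqref{eq_N}, $\Delta N_p=0$. Since $W\le N_p$ with equality at the identity, we get $\nabla W=0$ and $\Delta W\le0$. By Lemma \ref{lem_subharmonic}, the function $\Rad f$ is constant. Hence $\|f\|_1=\|\Rad f\|_q=\|f\|_p$, and $f$ is constant.\qed

\section{Matrix, Blaschke--Santal\'o, and Flag Inequalities}\label{sec_cor}

For $n=2k$, Theorem \ref{thm_HLS} becomes a convolution inequality on the space $\R^{k\times k}$ of square matrices. Let
\[
c_k=\int_{\R^{k\times k}}\det(I+A^TA)^{-k}\d A=\pi^{\frac{k^2}2}\prod_{i=1}^k\frac{\Gamma(\frac i2)}{\Gamma(\frac{k+i}2)}.
\]

\begin{corollary}
Let $p=2k/(2k+\lambda)$. For $-1<\lambda<0$ and non-negative $f,g\in L^p(\R^{k\times k})$,
\[
\int_{\R^{k\times k}}\int_{\R^{k\times k}}f(A)\,g(B)\,|\det(A-B)|^\lambda\d A\d B\le\gamma_{2k,k,\lambda}\,c_k^{-\frac\lambda k}\,\|f\|_p\|g\|_p,
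\]
and for $\lambda>0$ the reverse inequality holds. In both cases, equality is attained for $f(A)=g(A)=\det(I+A^TA)^{-k-\lambda/2}$.
\end{corollary}

\begin{proof}
Let $E_A\subset\R^{2k}$ be the graph of $A$, and set $w(A)=\det(I+A^TA)^{1/2}$. In this chart, $\d E=c_k^{-1}w(A)^{-2k}\d A$ and $w(A)\,w(B)\,[E_A,E_B]=|\det(A-B)|$. Apply Theorem \ref{thm_HLS} to $w^{2k+\lambda}f$ and $w^{2k+\lambda}g$.
\end{proof}

The limit $\lambda\to\infty$ gives the following result. For $k=1$, it is the Blaschke--Santal\'o inequality for origin-symmetric convex bodies.

\begin{corollary}
If $f$ and $g$ are non-negative and $f(E)\,g(F)\,[E,F]\le1$ for all $E\in\G_k$ and $F\in\G_{n-k}$, then
\[
\int_{\G_k}f(E)^n\d E\int_{\G_{n-k}}g(F)^n\d F\le1.
\]
Equality is attained for $f=1/J_\phi$ and $g=1/J_\phi$ with $\phi\in\sln$.
\end{corollary}

\begin{proof}
We may assume that $f$ and $g$ are bounded. For $\lambda>0$, Theorem \ref{thm_HLS} and the hypothesis give
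\[
\gamma_{n,k,\lambda}\big(\|f\|_n\|g\|_n\big)^{n+\lambda}\le B(f^{n+\lambda},g^{n+\lambda})\le\big(\|f\|_n\|g\|_n\big)^n.
\]
As $\lambda\to\infty$, we have $\gamma_{n,k,\lambda}^{1/\lambda}\to\max\,[E,F]=1$. The statement on equality follows from \eqref{eq_change}.
\end{proof}

Finally, Theorem \ref{thm_Radon} can be iterated. In the next result, the integral is taken with respect to the rotation invariant probability measure on the manifold of flags $E_1\subset\dots\subset E_m$ with $\dim E_i=k_i$.

\begin{corollary}
Let $0=k_0<k_1<\dots<k_m<k_{m+1}=n$ and $d_i=k_{i+1}-k_{i-1}$. For non-negative functions $f_i$ on $\G_{k_i}$,
\[
\int\prod_{i=1}^mf_i(E_i)\le\prod_{i=1}^m\|f_i\|_{\frac n{d_i}},
\]
with equality for constant functions.
\end{corollary}

\begin{proof}
We use induction on $m$, where the case $m=1$ is trivial. Let $k=k_m$ and $h_i=f_i^{k/d_i}$. By the induction hypothesis in $F=E_m$, the left side is at most
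\[
\int_{\G_k}f_m(F)\prod_{i<m}\Rad h_i(F)^{\frac{d_i}k}\d F.
\]
Since $\sum_{i<m}k_id_i=k_{m-1}k$ and $d_m=n-k_{m-1}$, H\"older's inequality and Theorem \ref{thm_Radon} bound this by
\[
\|f_m\|_{\frac n{d_m}}\prod_{i<m}\|\Rad h_i\|_{\frac n{k_i}}^{\frac{d_i}k}\le\|f_m\|_{\frac n{d_m}}\prod_{i<m}\|h_i\|_{\frac nk}^{\frac{d_i}k}=\prod_{i=1}^m\|f_i\|_{\frac n{d_i}}.\qedhere
\]
\end{proof}

\end{document}
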